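\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sD}{\mathscr D}
\newcommand{\sL}{\mathscr L}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\WUSF}{\mathsf{WUSF}}
\newcommand{\FUSF}{\mathsf{FUSF}}
\newcommand{\lra}{\leftrightarrow}

\title{Ends of Uniform Spanning Forests and the Capacity of Paths}
\author{Claude}
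\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the networks on which every component of the wired uniform spanning forest is one-ended, by a capacity criterion of the kind Lyons gave for percolation on trees. We also show that the components are one-ended on every network, recurrent or transient, in which any two disjoint rays have infinite effective conductance between them, and that this is the weakest sufficient condition preserved by shorting edges. It follows that Thomassen's anchored isoperimetric condition for transience already forces one-endedness, which answers a question of Lyons, Morris and Schramm.

The proofs condition on the \emph{leftmost path} of a given type in the forest. This also yields a form of Kolmogorov's estimate for critical branching processes that holds, with its sharp constant, on every network.
\end{abstract}

\maketitle

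\section{Introduction}

Exhaust an infinite, locally finite, connected graph by finite pieces and choose a uniform spanning tree of each. Pemantle \cite{Pem91} showed that these trees converge in law. The limit is the \textbf{free uniform spanning forest} ($\FUSF$) or the \textbf{wired uniform spanning forest} ($\WUSF$), according to whether the exterior of each piece is discarded or collapsed to a point. Benjamini, Lyons, Peres and Schramm \cite{BLPS} determined exactly when the $\WUSF$ is connected. This paper concerns the next question about its shape: when are its components \textbf{one-ended}, that is, free of bi-infinite simple paths?

The known answers mostly rely on symmetry or on isoperimetry. One-endedness was established for $\Z^d$ with $d\geq2$, and for Cayley graphs that are not two-ended, in \cite{Pem91,BLPS}. Aldous and Lyons \cite{AL07} treated transient unimodular random graphs of bounded degree. Hutchcroft removed the degree bound, first under a moment condition using the wired cycle-breaking dynamics \cite{H16}, and then in general using interlacements \cite{H18}. Recurrent unimodular graphs were settled by van Engelenburg and Hutchcroft \cite{vEH}, building on \cite{BvE}. Without symmetry, Lyons, Morris and Schramm \cite{LMS08} proved one-endedness under an isoperimetric inequality, and Hutchcroft \cite{H18} under an anchored inequality with an extra quantitative hypothesis. On any fixed graph, one-endedness has probability zero or one, for the wired forest \cite{H18} and for the free forest \cite{LY26}. To our knowledge, no criterion deciding between the two alternatives was known for general graphs.

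We give two such criteria, one for a network together with all its shortings and one for a single network. A \textbf{network} is a connected, locally finite multigraph $G=(V,E)$ with conductances $c:E\to(0,\infty)$. We write $c(v)$ for the total conductance at $v$, and $\cE(f)=\sum_e c(e)(f(e^+)-f(e^-))^2$ for the Dirichlet energy. For disjoint finite sets $A,B\subset V$, the \textbf{capacity} and the (wired) \textbf{effective conductance} are
\begin{align*}
\Capa(A)&=\inf\{\cE(f): f|_A=1,\ f\text{ finitely supported}\},\\
\cC(A\lra B)&=\inf\{\cE(f): f|_A=1,\ f|_B=0,\ f\text{ constant off a finite set}\}.
\end{align*}
For infinite sets we take suprema over finite subsets. A \textbf{ray} is an infinite simple path. A \textbf{shorting} of $G$ is a network obtained by increasing any of the conductances and contracting any collection of disjoint finite connected sets of vertices. In particular $G$ is a shorting of itself.

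\begin{thm}\label{thm:rays}
The following are equivalent for every infinite network $G$.
\begin{enumerate}
\item[(i)] $\cC(\alpha\lra\beta)=\infty$ for every two disjoint rays $\alpha,\beta$ in $G$.
\item[(ii)] In every shorting of $G$, all components of the $\WUSF$ are one-ended almost surely.
\end{enumerate}
If $G$ is transient, these conditions hold if and only if every ray in $G$ has infinite capacity.
\end{thm}

Thus (i) implies one-endedness, and every sufficient condition that is preserved by shorting implies (i). No rate of growth of the conductance is required, and neither is transience. For example, (i) holds for the product of $\Z^2$ with a finite connected graph, given any conductances bounded away from zero: for all large $k$, the $k$th square shell joins the two rays by a path of length $O(k)$, and $\sum 1/k=\infty$.

For $W\subset V$, write $|W|=\sum_{x\in W}c(x)$, and let $c(\partial W)$ be the total conductance of the edges leaving $W$.

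\begin{corollary}\label{cor:anchored}
Let $G$ be an infinite network with $c_0=\inf_e c(e)>0$, and let $o\in V$. Suppose that $c(\partial W)\geq\Phi(|W|)$ for every finite connected $W\ni o$, where $\Phi$ is positive and non-decreasing with $\int_1^\infty\Phi(s)^{-2}\,ds<\infty$. Then all components of the $\WUSF$ of $G$ are one-ended almost surely.
\end{corollary}

Lyons, Morris and Schramm \cite[Question 7.9]{LMS08} asked whether their isoperimetric hypothesis could be replaced by its anchored version. Corollary \ref{cor:anchored} answers this positively when the conductances are bounded below, a restriction that cannot be omitted \cite{H18}. The hypothesis is Thomassen's sufficient condition for transience. For $\Phi(s)=s^{1/2}\log^\theta (1+s)$ it covers all $\theta>1/2$, whereas \cite{H18} required $\theta>1$.

We turn to a single transient network. Its $\WUSF$ has a natural orientation towards infinity, and the \textbf{past} of $v$ consists of the vertices whose oriented path passes through $v$. Let $g(x,y)$ be the expected number of visits to $y$ by a random walk started at $x$, divided by $c(y)$. Let $g[A]$ be the matrix $(g(x,y))_{x,y\in A}$. For finite simple paths $\eta,\eta'$ starting at $v$, set
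\begin{equation}\label{eq:kernel}
K(\eta,\eta')=\frac{g(v,v)\,\det g[\eta\cup\eta']}{\det g[\eta]\,\det g[\eta']\,\prod_{e\in\eta\cap\eta'}c(e)}
\end{equation}
if $\eta\cup\eta'$ is a tree, and $K(\eta,\eta')=0$ otherwise. Define
\[
I_r(v)=\min_\nu\sum_{\eta,\eta'}\nu(\eta)\nu(\eta')K(\eta,\eta'),
\]
where $\nu$ ranges over probability measures on the simple paths of length $r$ starting at $v$.

\begin{thm}\label{thm:exact}
Let $G$ be a transient network. Almost surely, every ray contained in the past of a vertex has finite capacity. Moreover, the following are equivalent.
\begin{enumerate}
\item[(i)] All components of the $\WUSF$ are one-ended almost surely.
\item[(ii)] Almost surely, the $\WUSF$ contains no ray of finite capacity.
\item[(iii)] $I_r(v)\to\infty$ as $r\to\infty$, for every vertex $v$.
\end{enumerate}
\end{thm}

In the language of \cite{H18}, the first assertion says that every excessive end is indestructible. Condition (iii) extends Lyons's capacity criterion for percolation on trees \cite{Lyons92}. Proposition \ref{prop:general} gives a version of it for every network, recurrent or transient, and for the free forest as well. Condition (iii) is explicit but usually hard to evaluate. This is to be expected, since one-endedness is not a rough-isometry invariant \cite{H18}.

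Behind Theorems \ref{thm:rays} and \ref{thm:exact} is the following comparison between the $\WUSF$, which we denote by $F$, and the forest $F_v$ obtained by also wiring the vertex $v$ to infinity.

\begin{thm}\label{thm:kolmogorov}
Let $G$ be a transient network and let $0<a\leq b\leq\infty$. Let $\cP$ be any family of finite simple paths starting at $v$, each with capacity in $[a,b]$, and let $\sA$ be the set of forests that contain a member of $\cP$. Then
\[
\frac{\Capa(v)}{b}\,\P(F\in\sA)\;\leq\;\P(F_v\in\sA)\;\leq\;\frac{2\Capa(v)}{a}\,\P(F\in\sA).
\]
\end{thm}

On the $3$-regular tree the upper bound recovers the upper half of Kolmogorov's estimate, so the constant $2$ cannot be improved (Example \ref{ex:tree}). Earlier bounds of this type, such as those of \cite{H20,MNS}, assume high-dimensional behaviour of the random walk.

The method is as follows. We order the paths of $\cP$ lexicographically and condition on the identity of the \emph{leftmost} one in the forest. By negative association, this information can only help the forest to contain paths to the right of that one, or paths leading to the boundary. The first fact makes the second moment method sharp up to a factor of two. The second, together with a double count over a random ordering, gives Theorem \ref{thm:kolmogorov}. The leftmost survivor is a classical device for branching processes \cite{LPP95,Geiger}, and our second moment argument follows Benjamini, Pemantle and Peres \cite{BPP95}, with negative association in place of the Markov property. Effective conductance was first used to study $F_v$ in \cite{Morris,LMS08}, and the capacity of paths was connected to ends in \cite{H18}.

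\subsection{Consequences}
Let $h_v$ be the supremum of the capacities of the simple paths from $v$ in $F_v$. Suppose that $G$ is transient, that its $\WUSF$ has one-ended components, and that $c(x)\leq M$ for all $x$. Then for every $a>0$,
\[
\frac{\Capa(v)}{a+M}\leq\P(h_v>a)\leq\frac{2\Capa(v)}{a}.
\]
To see this, apply Theorem \ref{thm:kolmogorov} to the minimal paths of capacity greater than $a$. These have capacity at most $a+M$ by subadditivity, and $F$ contains one of them by Theorem \ref{thm:exact}. So when height is measured by capacity, the one-arm exponent is $1$ on all these networks, including $\Z^d$ for every $d\geq3$.

Theorem \ref{thm:kolmogorov} also holds on a finite network, with a sink playing the role of infinity (Proposition \ref{prop:finite}), and there it applies to the Abelian sandpile. Add a grain at $v$ to a uniform recurrent configuration on a finite graph. The expected number of waves of the avalanche that topple exactly the set $W$ is $\Capa(v)^{-1}$ times the probability that $W$ is the vertex set of the component of $v$ in $F_v$ \cite{IKP,JR08}. Hence, on every finite graph, the avalanche reaches a given set $U$ with probability at most
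\[
2\big/\min\{\Capa(\eta):\eta\text{ is a path from $v$ to $U$ avoiding the sink}\}.
\]

\section{The Wired Uniform Spanning Forest}\label{sec:background}

We collect the facts that we need. See \cite[Chapters 2, 4 and 10]{LP} for background.

\medskip
\noindent\textbf{Notation.} Self-loops play no role and are deleted. We identify a path with its set of vertices or its set of edges, as the context requires. For a finite set of edges $S$, put $w(S)=\prod_{e\in S}c(e)$.
\medskip

Let $H$ be a finite network with distinct vertices $v$ and $\partial$. For $A\not\ni\partial$, write $\Capa(A)=\cC(A\lra\partial)$. The \textbf{uniform spanning tree} $\tau$ of $H$ is chosen with probability proportional to $w(\tau)$. A \textbf{two-forest} is a spanning forest with exactly two components, one containing $v$ and the other containing $\partial$. Let $F_v$ be a two-forest chosen with probability proportional to $w$, and let $T_v$ be its component containing $v$. As a set of edges, $F_v$ is the uniform spanning tree of $H$ with $v$ and $\partial$ identified.

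If $Z_1$ and $Z_2$ are the total weights of the spanning trees and of the two-forests, Kirchhoff's formula states that
\begin{equation}\label{eq:kirchhoff}
Z_1/Z_2=\Capa(v).
\end{equation}
Conditioning a uniform spanning tree to contain a set of edges amounts to contracting those edges. Let $\eta$ be a simple path from $v$ that avoids $\partial$. Applying \eqref{eq:kirchhoff} in both $H$ and $H/\eta$ gives
\begin{equation}\label{eq:ratio}
\Capa(v)\,\P(\eta\subset\tau)=\Capa(\eta)\,\P(\eta\subset F_v).
\end{equation}
By Wilson's algorithm \cite{Wilson}, $\P(z\notin T_v\mid\eta\subset F_v)$ is the probability that a random walk from $z$ hits $\partial$ before $\eta$. Summing over the oriented edges $e$ whose tail $e^-$ lies on $\eta$, we obtain
\begin{equation}\label{eq:escape}
\Capa(\eta)=\sum_{e:\,e^-\in\eta}c(e)\,\P(e^+\notin T_v\mid\eta\subset F_v).
\end{equation}

Let $g$ be the Green function of the walk killed at $\partial$, normalised as in the introduction, so that $g$ is the inverse of the Laplacian on the remaining vertices. Let $S$ be a tree containing $v$ but not $\partial$. By the matrix-tree theorem and Jacobi's identity for complementary minors, the two-forests containing $S$ have total weight $Z_1w(S)\det g[S]$. Therefore
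\begin{equation}\label{eq:det}
\P(S\subset F_v)=w(S)\det g[S]\big/g(v,v).
\end{equation}
Similarly, $\P(S\subset\tau)=w(S)\det g[S\setminus\{\partial\}]$ for every tree $S$ containing $\partial$.

Feder and Mihail \cite{FM92} (see also \cite[Theorem 4.4]{BLPS}) proved that conditioning a uniform spanning tree to contain an edge cannot raise the probability of an increasing event that ignores that edge. Contracting one edge at a time gives the following form of this \textbf{negative association}. Let $F$ be $\tau$ or $F_v$, let $S\subset S'$ be sets of edges with $\P(S'\subset F)>0$, and let $\sD$ be a decreasing event that ignores the edges of $S'\setminus S$. Then
\begin{equation}\label{eq:NA}
\P(\sD\mid S'\subset F)\geq\P(\sD\mid S\subset F).
\end{equation}

Now let $G$ be infinite, and let $V_1\subset V_2\subset\cdots$ be finite connected sets with union $V$. Let $G_n$ be the network induced on $V_n$, and let $G_n^*$ be obtained from $G$ by identifying $V\setminus V_n$ to a single vertex $\partial_n$. The $\FUSF$ and $\WUSF$ are the weak limits of the uniform spanning trees of $G_n$ and $G_n^*$. For finite sets $A$ and $B$, the quantities $\cC(A\lra\partial_n)$ and $\cC(A\lra B)$ computed in $G_n^*$ decrease to $\Capa(A)$ and $\cC(A\lra B)$ computed in $G$.

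Suppose that $G$ is transient. Then the trees of $G_n^*$ oriented towards $\partial_n$ converge to the \textbf{oriented} $\WUSF$, in which each vertex has exactly one outgoing edge \cite[Theorem 5.1]{BLPS}. The two-forests of $G_n^*$ converge to a forest $F_v$, and we again write $T_v$ for its component containing $v$. Formula \eqref{eq:det} passes to the limit, where the matrices $g[S]$ are positive definite. By Wilson's algorithm, $\P(x\in T_v)$ is the probability that a random walk from $x$ hits $v$. We use one further result, from \cite{JR08} and \cite[Proposition 3.1 and errata]{LMS08}.

\begin{prop}\label{prop:LMS}
Let $G$ be transient. All components of the $\WUSF$ are one-ended almost surely if and only if $T_v$ is almost surely finite for every $v$.
\end{prop}

\section{The Leftmost Path}\label{sec:leftmost}

Throughout this section $H$ is a finite network and $F$ is either $\tau$ or $F_v$. Let $\cP$ be a non-empty family of simple paths with a common initial vertex, each contained in $F$ with positive probability. Assume that $\cP$ is \textbf{prefix-free}, meaning that no member is a proper initial segment of another. Let $\sA$ be the set of forests containing a member of $\cP$.

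Fix a total order on the edges of $H$, and order $\cP$ lexicographically, viewing each path as a sequence of edges. For a forest $t\in\sA$, the \textbf{leftmost path} $\lambda(t)$ is the least member of $\cP$ contained in $t$. Let $\sL_\eta$ be the event that $F\in\sA$ and $\lambda(F)=\eta$. Then
\[
\sL_\eta=\{\eta\subset F\}\cap\sD_\eta,\qquad \sD_\eta=\{F\text{ contains no }\pi\in\cP\text{ with }\pi<\eta\},
\]
and the event $\sD_\eta$ is decreasing.

\begin{lem}\label{lem:left}
For every $\eta\in\cP$, the inequality
\[
\P(\sL_\eta\cap\{S\subset F\})\geq\P(\sL_\eta)\,\P(S\subset F\mid\eta\subset F)
\]
holds in each of the following cases:
\begin{enumerate}
\item[(a)] $S\in\cP$ and $S\geq\eta$;
\item[(b)] $F=F_v$, the paths of $\cP$ start at $v$, and $S$ is a simple path ending at $\partial$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\P(\eta\cup S\subset F)>0$. We claim that if $F$ contains $\eta\cup S$ and also contains some $\pi\in\cP$ with $\pi<\eta$, then $\pi$ uses no edge of $S\setminus\eta$.

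In case (b) this is clear, since $\pi$ and $S$ lie in different components of $F_v$. In case (a), suppose that $\pi$ and $S$ share an edge $e$. They start at the same vertex and lie in a forest, so they agree up to and including $e$. Since $\pi<\eta\leq S$ and $\cP$ is prefix-free, $\eta$ begins with the same segment. Hence $e\in\eta$, proving the claim.

Let $\sD'$ be the event that $F$ contains no $\pi\in\cP$ that both precedes $\eta$ and is edge-disjoint from $S\setminus\eta$. This event is decreasing, ignores $S\setminus\eta$, and contains $\sD_\eta$. By the claim, it coincides with $\sD_\eta$ on $\{\eta\cup S\subset F\}$. Thus \eqref{eq:NA} gives
\[
\P(\sD_\eta\mid\eta\cup S\subset F)=\P(\sD'\mid\eta\cup S\subset F)\geq\P(\sD'\mid\eta\subset F)\geq\P(\sD_\eta\mid\eta\subset F).
\]
Multiplying by $\P(\eta\cup S\subset F)$ completes the proof.
\end{proof}

\subsection{The second moment method is sharp}
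Define
\begin{align*}
K(\eta,\eta')&=\frac{\P(\eta\cup\eta'\subset F)}{\P(\eta\subset F)\,\P(\eta'\subset F)},\\
I(\cP)&=\min_\nu\sum_{\eta,\eta'\in\cP}\nu(\eta)\nu(\eta')K(\eta,\eta'),
\end{align*}
where $\nu$ ranges over probability measures on $\cP$. When $F=F_v$ and the paths start at $v$, formula \eqref{eq:det} shows that $K$ is the kernel \eqref{eq:kernel}.

\begin{prop}\label{prop:second}
$1/I(\cP)\leq\P(F\in\sA)\leq 2/I(\cP)$.
\end{prop}

\begin{proof}
Given $\nu$, let $Y=\sum_\eta\nu(\eta)\mathbf 1(\eta\subset F)/\P(\eta\subset F)$. Then $\E Y=1$ and $\E Y^2=\sum\nu(\eta)\nu(\eta')K(\eta,\eta')$, and $Y=0$ unless $F\in\sA$. The lower bound follows from the Cauchy--Schwarz inequality.

For the upper bound, take $\nu(\eta)=\P(\sL_\eta)/\P(F\in\sA)$. By Lemma \ref{lem:left}(a) and the symmetry of $K$,
\begin{align*}
1=\E Y&=\sum_{\eta\leq\eta'}\nu(\eta')\,\frac{\P(\sL_\eta\cap\{\eta'\subset F\})}{\P(\eta'\subset F)}\\
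&\geq\P(F\in\sA)\sum_{\eta\leq\eta'}\nu(\eta)\nu(\eta')K(\eta,\eta')\geq\tfrac12\,\P(F\in\sA)\,I(\cP).\qedhere
\end{align*}
\end{proof}

\subsection{The capacity of the leftmost path}

\begin{prop}\label{prop:finite}
Let $\cP$ be any family of simple paths in $H$ that start at $v$, avoid $\partial$, and have capacity in $[a,b]$, where $a>0$. Let $\sA$ be the set of forests containing one of them. Then
\[
\frac{\Capa(v)}{b}\,\P(\tau\in\sA)\leq\P(F_v\in\sA)\leq\frac{2\Capa(v)}{a}\,\P(\tau\in\sA).
\]
\end{prop}

\begin{proof}
Discarding every path that has a proper initial segment in $\cP$ does not change $\sA$, so we may assume that $\cP$ is prefix-free and non-empty. We write $\sL_\eta(F)$ and $\sD_\eta(F)$ to indicate which forest is meant.

\emph{Lower bound.} Add to $H$ a new edge $e_*$ from $v$ to $\partial$. Conditioning the uniform spanning tree of the enlarged network to contain $e_*$ gives $F_v\cup\{e_*\}$, and conditioning it to omit $e_*$ gives $\tau$. By \eqref{eq:NA} with $S=\eta$ and $S'=\eta\cup\{e_*\}$,
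\[
\P(\sD_\eta(F_v)\mid\eta\subset F_v)\geq\P(\sD_\eta(\tau)\mid\eta\subset\tau).
\]
Together with \eqref{eq:ratio}, this gives $\Capa(\eta)\,\P(\sL_\eta(F_v))\geq\Capa(v)\,\P(\sL_\eta(\tau))$. Summing over $\eta$ proves the lower bound.

\emph{Upper bound.} For a two-forest $t\in\sA$, let $X(t)$ be the total conductance of the edges that join $\lambda(t)$ to the component of $\partial$ in $t$. Put $X(t)=0$ if $t\notin\sA$. We estimate $\E X(F_v)$ in two ways.

The event $\{z\notin T_v\}$ is the disjoint union of the events $\{S\subset F_v\}$ over the simple paths $S$ from $z$ to $\partial$. Lemma \ref{lem:left}(b) therefore gives
\[
\P(\sL_\eta(F_v)\cap\{z\notin T_v\})\geq\P(\sL_\eta(F_v))\,\P(z\notin T_v\mid\eta\subset F_v).
\]
Using \eqref{eq:escape}, we deduce that for every ordering of the edges,
\begin{equation}\label{eq:Xlower}
\E X(F_v)\geq\sum_{\eta\in\cP}\P(\sL_\eta(F_v))\Capa(\eta)\geq a\,\P(F_v\in\sA).
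\end{equation}

Next, given a spanning tree $T$, let $\gamma=\langle\gamma_0,\ldots,\gamma_\ell\rangle$ be its path from $v$ to $\partial$. Let $e_k$ be the edge of $\gamma$ from $\gamma_k$ to $\gamma_{k+1}$, and put $T^k=T\setminus\{e_k\}$. The map $(T,k)\mapsto(T^k,e_k)$ is a bijection onto the pairs consisting of a two-forest and an edge joining its two components, and $w(T)=w(T^k)c(e_k)$. Hence, by \eqref{eq:kirchhoff},
\begin{equation}\label{eq:count}
\E X(F_v)=\Capa(v)\,\E N(\tau),
\end{equation}
where $N(T)$ is the number of $k<\ell$ such that $T^k\in\sA$ and $\gamma_k\in\lambda(T^k)$. Clearly $N(T)=0$ if $T\notin\sA$.

Now choose the order on the edges uniformly at random. We claim that for every fixed $T$, the average of $N(T)$ is at most $2$. Every path from $v$ in $T$ follows $\gamma$ for a while and then never returns to it. Let $k_1<\cdots<k_m$ be the indices $k$ for which $T$ contains a member of $\cP$ whose last vertex on $\gamma$ is $\gamma_k$. Choose such a member $\pi_i$ for each $k_i$. None of these choices depends on the order, and only the indices $k_1,\ldots,k_m$ can contribute to $N(T)$.

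If $i<m$, then $\pi_i$ does not end at $\gamma_{k_i}$, since it would otherwise be a proper initial segment of $\pi_m$. So $\pi_i$ leaves $\gamma$ at $\gamma_{k_i}$ along some edge $d_i$. Suppose that $k_j$ contributes to $N(T)$, and let $i<j$. Both $\lambda(T^{k_j})$ and $\pi_i$ are contained in $T^{k_j}$. They agree up to $\gamma_{k_i}$, after which the first uses $e_{k_i}$ and the second uses $d_i$. Since the first is leftmost, we must have
\[
e_{k_i}<d_i\qquad\text{for every }i<j.
\]
These $2(j-1)$ edges are distinct, so this event has probability $2^{-(j-1)}$. Summing over $j$ proves the claim.

Averaging \eqref{eq:Xlower} and \eqref{eq:count} over the order now gives
\[
a\,\P(F_v\in\sA)\leq2\Capa(v)\,\P(\tau\in\sA).\qedhere
\]
\end{proof}

Orient $\tau$ towards $\partial$. Let $\gamma$ be its path from $v$ to $\partial$, and let $B$ be the set of vertices of $\gamma$ other than $v$.

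\begin{corollary}\label{cor:past}
For every $a>0$, the probability that the past of $v$ in $\tau$ contains a simple path $\eta$ from $v$ with $\cC(\eta\lra B)\geq a$ is at most $2c(v)/a$.
\end{corollary}

\begin{proof}
Given $\gamma$, the remaining edges of $\tau$ form the uniform spanning tree of $H/\gamma$. This is the forest $F_v$ of the network $H/B$, with $B$ in the role of $\partial$, and its component $T_v$ is the past of $v$ in $\tau$. Apply Proposition \ref{prop:finite} in $H/B$, noting that $\cC(v\lra B)\leq c(v)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:exact} and \ref{thm:kolmogorov}}

\begin{proof}[Proof of Theorem \ref{thm:kolmogorov}]
If $\cP$ is finite, then $\sA$ depends on finitely many edges, and the capacities of the members of $\cP$ in $G_n^*$ converge to their capacities in $G$. The claim then follows from Proposition \ref{prop:finite} by letting $n\to\infty$. In general $\cP$ is countable, and we take an increasing union of finite subfamilies.
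\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Apply Corollary \ref{cor:past} in $G_n^*$. Since $\partial_n\in B$, the conductance $\cC(\eta\lra B)$ is at least the capacity of $\eta$ in $G$. Restrict to paths of length at most $r$, so that the event depends on finitely many oriented edges. Letting $n\to\infty$ and then $r\to\infty$, we find that in the oriented $\WUSF$,
\begin{equation}\label{eq:pasttail}
\P(\text{the past of $v$ contains a path $\eta$ from $v$ with }\Capa(\eta)\geq a)\leq\frac{2c(v)}{a}.
\end{equation}
Here the paths are finite and simple. Letting $a\to\infty$ shows that, almost surely, every ray from $v$ in the past of $v$ has finite capacity. Every ray in the past of $v$ shares a tail with such a ray, and capacity is subadditive and finite on finite sets. This proves the first assertion.

(ii)$\Rightarrow$(i). Suppose that the forest contains a bi-infinite simple path through $v$. Each vertex has only one outgoing edge, so at least one half of this path lies in the past of $v$. That half is a ray of finite capacity.

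(i)$\Rightarrow$(ii). If (ii) fails, there are $v$, $b<\infty$ and $p>0$ such that the $\WUSF$ contains a ray from $v$ of capacity at most $b$ with probability $p$. Apply the lower bound of Theorem \ref{thm:kolmogorov} to the paths of length $r$ from $v$ with capacity at most $b$. It shows that $T_v$ contains a simple path of length $r$ with probability at least $p\Capa(v)/b$, for every $r$. So $T_v$ is infinite with positive probability, and (i) fails by Proposition \ref{prop:LMS}.

(i)$\Leftrightarrow$(iii). Apply Proposition \ref{prop:second} to the two-forest of $G_n^*$ and the finite family of simple paths of length $r$ from $v$. The kernels converge to \eqref{eq:kernel} as $n\to\infty$, so
\[
\frac1{I_r(v)}\leq\P(T_v\text{ contains a simple path of length $r$ from $v$})\leq\frac2{I_r(v)}.
\]
Thus $T_v$ is almost surely finite if and only if $I_r(v)\to\infty$, and we conclude by Proposition \ref{prop:LMS}.
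\end{proof}

The same argument gives a criterion for both forests on an arbitrary infinite network. Fix a vertex $v$. In the wired case let $(H_n,o_n)=(G_n^*,\partial_n)$. In the free case let $H_n=G_n$, and choose vertices $o_n\in V_n$ whose distance from $v$ in $G$ tends to infinity. Let $\cP_{n,r}$ be the family of simple paths in $H_n$ that start at $o_n$, pass through $v$, and end exactly $r$ steps later. Define $I(\cP_{n,r})$ using the uniform spanning tree of $H_n$, with $I(\emptyset)=\infty$. By the formula following \eqref{eq:det}, its kernel is again an explicit ratio of determinants of the Green function killed at $o_n$.

\begin{prop}\label{prop:general}
Let $J=\limsup_{r\to\infty}\limsup_{n\to\infty}1/I(\cP_{n,r})$. The probability that $v$ lies on a bi-infinite simple path of the $\WUSF$, or respectively of the $\FUSF$, is between $J$ and $2J$. In particular, all components are one-ended almost surely if and only if $J=0$ for every $v$.
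\end{prop}

\begin{proof}
The family $\cP_{n,r}$ is prefix-free. Suppose that $o_n$ is at distance more than $r$ from $v$. Then a spanning tree of $H_n$ contains a member of $\cP_{n,r}$ if and only if it contains a simple path of length $2r$ with midpoint $v$. For fixed $r$ and large $n$, the latter event depends on a fixed finite set of edges. Apply Proposition \ref{prop:second}, and let $n\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:rays}}

\subsection{Sufficiency}

\begin{proof}[Proof that \textup{(i)} implies \textup{(ii)}]
First observe that (i) passes to every shorting $G'$ of $G$. Indeed, two disjoint rays of $G'$ lift to disjoint infinite connected subsets of $G$, each of which contains a ray. Moreover, lifting a function from $G'$ to $G$ does not increase its energy. So it suffices to prove one-endedness for $G$ itself.

Fix a vertex $v$. Let $a_r$ be the minimum of $\cC(\eta\lra\eta')$ over pairs of disjoint simple paths of length $r$, with $\eta$ starting at $v$ and $\eta'$ starting at a neighbour of $v$. Put $a_r=\infty$ if there is no such pair. Conductance increases when the paths are extended, so $a_r$ is non-decreasing. If it were bounded, K\"onig's lemma would produce two disjoint rays with finite conductance between them. Hence $a_r\to\infty$.

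Let $\sB_r$ be the event that the forest contains a simple path of length $2r+2$ with midpoint $v$. Take $n$ so large that $V_n$ contains the ball of radius $r+1$ about $v$, and consider the uniform spanning tree of $G_n^*$. On $\sB_r$, at least one half of the path lies in the past of $v$. So the past contains a simple path $\eta$ of length $r$ from $v$. The set $B$ of Corollary \ref{cor:past} is disjoint from $\eta$ and contains a path $\eta'$ of length $r$ in $G$ starting at a neighbour of $v$. Therefore the conductance between $\eta$ and $B$ in $G_n^*$ is at least $a_r$, and Corollary \ref{cor:past} gives
\[
\P(\sB_r)\leq2c(v)/a_r.
\]
This bound passes to the $\WUSF$ as $n\to\infty$. Letting $r\to\infty$ shows that $v$ almost surely lies on no bi-infinite simple path.
\end{proof}

\subsection{Necessity}

\begin{lem}\label{lem:reduce}
Suppose that condition \textup{(i)} of Theorem \ref{thm:rays} fails. If $G$ is transient, it contains a ray of finite capacity. If $G$ is recurrent, it has a transient shorting that contains a ray of finite capacity.
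\end{lem}

\begin{proof}
Let $\alpha,\beta$ be disjoint rays with $\cC(\alpha\lra\beta)<L<\infty$, and write $\alpha_n,\beta_n$ for their initial segments of length $n$. Choose $f_n:V\to[0,1]$ with $\cE(f_n)<L$ that equals $1$ on $\alpha_n$, equals $0$ on $\beta_n$, and equals a constant $t_n$ off a finite set. After exchanging the rays and replacing $f_n$ by $1-f_n$ if necessary, we have $t_n\leq1/2$ for infinitely many $n$. For these $n$ the function $\max(2f_n-1,0)$ has finite support, so $\Capa(\alpha)\leq4L$. This settles the transient case.

Suppose that $G$ is recurrent, and let $f$ be a subsequential pointwise limit of the $f_n$. Then $f=1$ on $\alpha$, $f=0$ on $\beta$, and $\cE(f)\leq L$. By recurrence there are finitely supported $\chi_n:V\to[0,1]$ with $\chi_n=1$ on $\alpha_n$ and $\cE(\chi_n)\leq1$. The function $\min(f,\chi_n)$ is finitely supported, equals $1$ on $\alpha_n$, vanishes on $\beta$, and has energy at most $L+1$. Add $2^i$ to the conductance of the $i$th edge of $\beta$, for every $i$. This makes the network transient and leaves these energies unchanged, so $\alpha$ has finite capacity in the new network.
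\end{proof}

\begin{lem}\label{lem:short}
Let $G$ be a transient network containing a ray $\alpha$ of finite capacity. Then $G$ has a shorting whose $\WUSF$ has a component with more than one end with positive probability.
\end{lem}

\begin{proof}
We contract long segments of $\alpha$, separated by gaps of unit conductance. The gaps keep the ray recurrent, while the long segments make the walk likely to travel all the way back along it.

\emph{Step 1: the trace on the ray.} Write $\alpha=\langle x_i\rangle_{i\geq0}$. For $i\neq j$, let $q_{ij}$ be $c(x_i)$ times the probability that a walk from $x_i$ makes its first return to $\alpha$ at $x_j$. Let $\kappa_i$ be $c(x_i)$ times the probability that it never returns to $\alpha$. Then $q$ is symmetric, $q_{i,i+1}>0$, and $\sum_jq_{ij}<\infty$. The walk on $G$, watched when it moves to a different vertex of $\alpha$, is the walk on $\N$ with conductances $q$ and killing weights $\kappa$. Adding $t$ to the conductance of the edge of $\alpha$ from $x_i$ to $x_{i+1}$ adds $t$ to $q_{i,i+1}$ and changes nothing else. Contracting a segment of $\alpha$ identifies the corresponding indices.

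Put $Q(\varphi)=\sum_{i<j}q_{ij}(\varphi_i-\varphi_j)^2$. Capacities are determined by escape probabilities, so they are the same for the two walks:
\[
\Capa(\{x_0,\ldots,x_n\})=\inf\Big\{Q(\varphi)+\sum_i\kappa_i\varphi_i^2:\varphi|_{[0,n]}=1,\ \varphi\text{ finitely supported}\Big\}.
\]
It follows that $\sum_i\kappa_i\leq\Capa(\alpha)<\infty$, and that the sets $[0,n]$ have bounded capacity for $q$ without killing.

A network exhausted by finite sets of bounded capacity is recurrent. Otherwise, take a unit flow to infinity of finite energy and pair it with the gradient of a test function for the $n$th set. By Cauchy--Schwarz, the energy of the flow outside that set would be bounded below uniformly in $n$, which is impossible. In particular, $q$ is recurrent.

\emph{Step 2: the shorting.} We choose intervals $J_s=[m_s,n_s]$ recursively, starting with $m_1=0$. Given $m_s$, choose $n_s\geq m_s$ so large that
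\[
\varepsilon_s:=\sum_{i<m_s}\sum_{j>n_s}q_{ij}+\sum_{j>n_s}\kappa_j\leq2^{-2s-3}.
\]
For $m>n_s$, let $C(m)$ be the effective conductance for $q$ between $[0,n_s]$ and $[m,\infty)$, and put $C(n_s)=\infty$. By recurrence, $C(m)\to0$. Let $m_{s+1}$ be the least $m$ with $C(m)\leq1$. As the conductance of the edge of $\alpha$ between $m_{s+1}-1$ and $m_{s+1}$ is raised to infinity, the conductance between $[0,n_s]$ and $[m_{s+1},\infty)$ increases continuously to $C(m_{s+1}-1)>1$. We raise it until this conductance is exactly $1$.

Let $q'$ denote the conductances after all of these increases, and let $Q'$ be the corresponding energy. The increase made at any other stage is internal to $[0,n_s]$ or to $[m_{s+1},\infty)$. Hence, for every $s$,
\begin{equation}\label{eq:gap}
\min\big\{Q'(\varphi):\varphi|_{[0,n_s]}=1,\ \varphi|_{[m_{s+1},\infty)}=0\big\}=1.
\end{equation}
The sums $\varepsilon_s$ involve no pair of consecutive indices, so they are the same for $q'$ as for $q$.

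Let $G'$ be the shorting obtained by making these increases and contracting each $J_s$ to a vertex $v_s$. It is transient. The minimisers in \eqref{eq:gap} are constant on each of the contracted intervals, so by Step 1 the contracted network $q'$ without killing is recurrent.

\emph{Step 3: the walk returns to $v_1$.} Let $\psi$ minimise $Q'(\psi)+\sum_i\kappa_i\psi_i^2$ among all functions $\N\to[0,1]$ that are constant on each $J_s$ and equal to $1$ on $J_1$. The constant function $1$ has finite energy, so a minimiser exists by compactness and Fatou's lemma. It is harmonic for the killed walk away from $J_1$. By recurrence, that walk almost surely hits $J_1$ or is killed. Hence the value $p_s$ of $\psi$ on $J_s$ is the probability that the walk on $G'$ started at $v_s$ hits $v_1$.

Compare $\psi$ with the function that agrees with $\psi$ on $[0,n_s]$ and equals $p_s$ on $(n_s,\infty)$. The latter has no energy on pairs inside $[m_s,\infty)$. Its remaining terms exceed those of $\psi$ by at most $\varepsilon_s$ in total. Minimality therefore gives
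\begin{equation}\label{eq:tailenergy}
\sum_{m_s\leq i<j}q'_{ij}(\psi_i-\psi_j)^2\leq\varepsilon_s.
\end{equation}

Suppose that $p_s\neq p_{s+1}$. Let $\varphi$ equal $1$ on $[0,n_s]$ and $0$ on $[m_{s+1},\infty)$, and in between let it be $(\psi-p_{s+1})/(p_s-p_{s+1})$ truncated to $[0,1]$. By \eqref{eq:tailenergy}, the pairs inside $[m_s,n_{s+1}]$ contribute at most $\varepsilon_s/(p_s-p_{s+1})^2$ to $Q'(\varphi)$. Any other pair $i<j$ that contributes satisfies either $i<m_s$ and $j>n_s$, or $i<m_{s+1}$ and $j>n_{s+1}$. So \eqref{eq:gap} yields
\[
1\leq\frac{\varepsilon_s}{(p_s-p_{s+1})^2}+\varepsilon_s+\varepsilon_{s+1}.
\]
Thus in all cases $|p_s-p_{s+1}|\leq\sqrt{2\varepsilon_s}\leq2^{-s-1}$. Since $p_1=1$, we have $p_s\geq1/2$ for every $s$.

In $G'$ we therefore have $\P(v_s\in T_{v_1})\geq1/2$ for every $s$, and so $T_{v_1}$ is infinite with probability at least $1/2$. The lemma follows from Proposition \ref{prop:LMS}.
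\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:rays}]
A shorting of a shorting is a shorting, so Lemmas \ref{lem:reduce} and \ref{lem:short} show that (ii) fails whenever (i) does. Now let $G$ be transient. If every ray has infinite capacity, then (i) holds by Lemma \ref{lem:reduce}. If some ray has finite capacity, then (ii) fails by Lemma \ref{lem:short}.
\end{proof}

\section{Isoperimetry and Examples}

\begin{proof}[Proof of Corollary \ref{cor:anchored}]
We show that every simple path $\eta$ of length $r\geq1$ from $o$ satisfies
\begin{equation}\label{eq:iso}
\Capa(\eta)^{-1}\leq\int_{c_0r}^\infty\Phi(s)^{-2}\,ds.
\end{equation}
This is a standard level-set argument; compare \cite{LMS08}. Let $u$ be the voltage of the unit current from $\eta$ to $\partial_n$ in $G_n^*$, with $u(\partial_n)=0$, and let $R$ be its value on $\eta$. For $0<t<R$, the set $W_t=\{u>t\}$ contains $\eta$ and is connected, by the maximum principle. Writing $|du(e)|=|u(e^+)-u(e^-)|$, we have $\sum_{e\in\partial W_t}c(e)|du(e)|=1$.

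Regard each edge as a unit interval on which $u$ is linear. Let $m(t)$ be the sum over edges $e$ of $c(e)$ times the length of the part of $e$ on which $u>t$. Then $m$ is non-increasing and piecewise linear, possibly with jumps, and $c_0r\leq m(t)\leq|W_t|$. For all but finitely many $t$, Cauchy--Schwarz gives
\[
-m'(t)=\sum_{e\in\partial W_t}\frac{c(e)}{|du(e)|}\geq c(\partial W_t)^2\geq\Phi(m(t))^2.
\]
Dividing by $\Phi(m(t))^2$ and integrating over $(0,R)$ bounds $R$ by the right side of \eqref{eq:iso}. Letting $n\to\infty$ proves \eqref{eq:iso}.

It follows that $G$ is transient and that every ray from $o$ has infinite capacity. Every other ray shares a tail with one of these, so Theorem \ref{thm:rays} applies.
\end{proof}

Combining \eqref{eq:iso} with \eqref{eq:pasttail} also gives a rate. The past of $o$ contains a simple path of length $r$ from $o$ with probability at most $2c(o)\int_{c_0r}^\infty\Phi^{-2}$. Under anchored expansion this is $O(1/r)$.

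\begin{remark}
The earlier transient results of \cite{LMS08,AL07,H16,H18} that do not concern anchored inequalities follow from one observation: if $A$ is infinite and $\Capa(A)<\infty$, then $\Capa(x)\to0$ along $A$. To prove it, choose a finite $A'\subset A$ with $\Capa(A')\geq\Capa(A)-\varepsilon$. Choose a finitely supported $f$ with $f|_{A'}=1$ and $\cE(f)\leq\Capa(A)+\varepsilon$. For $x\in A$ outside the support of $f$, choose $f'$ in the same way for $A'\cup\{x\}$. Then
\[
\Capa(x)\leq\cE(f'-f)=2\cE(f)+2\cE(f')-4\cE\big(\tfrac{f+f'}2\big)\leq8\varepsilon.
\]

Thus Theorem \ref{thm:rays} applies whenever the vertex capacities are bounded below, as they are under the isoperimetric hypothesis of \cite{LMS08}.

In a transient unimodular random network, consider the vertices with infinite past. Each has one parent and at least one child of the same kind, so by the mass transport principle they form disjoint bi-infinite oriented paths. By Theorem \ref{thm:exact}, vertex capacities tend to zero in the backward direction along each path. A path containing a vertex of capacity at least $\varepsilon$ therefore contains a first such vertex, and having every vertex of the path send it unit mass contradicts the mass transport principle. Since $\varepsilon>0$ is arbitrary, there are no such paths.
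\end{remark}

\begin{example}[The constant $2$ is sharp]\label{ex:tree}
On the $3$-regular tree, $\Capa(v)=3/2$ and every simple path of length $r$ has capacity $(r+3)/2$. Theorem \ref{thm:kolmogorov} bounds the probability that $T_v$ reaches distance $r$ by $6/(r+3)$. By Wilson's algorithm, $T_v$ is the cluster of $v$ in Bernoulli$(1/2)$ bond percolation. Below the root this is a critical branching process with offspring variance $1/2$. By Kolmogorov's estimate, the true probability is asymptotic to $\frac32\cdot\frac4r=\frac6r$.
\end{example}

\begin{example}[Shortings are needed in Theorem \ref{thm:rays}]
Let $\alpha=\langle x_i\rangle_{i\geq0}$ be a ray whose edge $e_i$ from $x_{i-1}$ to $x_i$ has conductance $4^{-i}$. Join each $x_i$, by an edge of conductance $4^{-i}$, to the root of its own infinite binary tree with unit conductances. Then $\Capa(\alpha)<\infty$, so condition (i) of Theorem \ref{thm:rays} fails. Every ray that does not share a tail with $\alpha$ ends up in one of the binary trees and has infinite capacity.

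The endpoints of $e_i$ are joined through infinity by a route of resistance at most $2\cdot4^i$ that avoids $e_i$. By Kirchhoff's formula, $e_i$ lies in the $\WUSF$ with probability at most $2/3$. By negative association, the forest almost surely contains no tail of $\alpha$. Theorem \ref{thm:exact} now shows that all of its components are one-ended.
\end{example}

\end{document}
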